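\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\def\cX{{\mathcal X}}
\def\cH{{\mathcal H}}
\def\cM{{\mathcal M}}
\def\cJ{{\mathcal J}}
\def\bC{{\mathbb C}}
\def\ft{{\mathfrak t}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fd{{\mathfrak d}}
\def\MA{{\rm MA}}
\def\Ent{{\rm Ent}}
\def\Aut{{\rm Aut}}
\let\ep=\varepsilon
\let\vp=\varphi

\title[A minimum principle]{A minimum principle for the Mabuchi functional and extremal metrics in K\"ahler families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two results on holomorphic families of compact K\"ahler manifolds, neither of which requires projectivity. The first is a minimum principle: the infimum of the Mabuchi functional on the fibres defines a positive current in the CM class, whether or not it is attained. The second says that, once a torus of symmetries is fixed, the fibres on which the torus is not maximal or there is no extremal metric form an analytic subset of the base. In particular, having constant scalar curvature and no holomorphic vector field with zeros is an open condition in the analytic Zariski topology. Both results extend across singular fibres.
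\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$. The critical points of the Mabuchi functional $\cM$ on its space of K\"ahler potentials are the metrics of constant scalar curvature (cscK). Berman--Berndtsson \cite{BB} and Chen--Li--P\u aun \cite{CLP} proved that $\cM$ is convex along weak geodesics, so that these critical points are minimizers. L.~Li \cite{Li} showed that the convexity is strict between non-degenerate minimizers, in the sense that the geodesic joining them comes from a holomorphic vector field.

A geodesic is a family of metrics over an annulus, in which the complex structure stays fixed. In this paper we let the complex structure move, and we ask what convexity and strict convexity then say about the minimum of $\cM$ and about its minimizers.

Throughout, $\pi:\cX\to B$ is a proper surjective holomorphic map between connected complex manifolds, with connected fibres, and $\Omega$ is a K\"ahler form on $\cX$. Let $B^\circ$ be the set of regular values. For $b\in B^\circ$ we have a K\"ahler manifold $(X_b,\omega_b)$ of dimension $n\geq 1$ and volume $V=\int\omega_b^n$. We also fix a compact torus $T$, \emph{possibly trivial}, which acts effectively on $\cX$ by holomorphic isometries, preserves each fibre, and has a moment map $\mu$. Put
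$$\cH_b:=\{\vp\in C^\infty(X_b)^T;\ \ \omega_b+dd^c\vp>0\}.$$
Let $\cM_b$ be the Mabuchi functional on $\cH_b$ relative to $T$, with $\cM_b(0)=0$. Its critical points are the extremal metrics with scalar curvature $\ell(\mu_\vp)$, where $\ell$ is the extremal affine function and $\mu_\vp$ is the moment map of the metric. For trivial $T$, $\ell$ is the average scalar curvature and $\cM_b$ is the usual functional.

The first part of the paper concerns the function
$$m(b):=\inf_{\cH_b}\cM_b\in[-\infty,0].$$
Let $\kappa=dd^c\log\omega_b^n$ be the curvature of the relative canonical bundle $K_{\cX/B}$ over $B^\circ$, and put
\begin{equation}\label{theta}
\theta:=\frac1V\,\pi_*\Big(\kappa\wedge\Omega^n+\frac{\ell(\mu)}{n+1}\,\Omega^{n+1}\Big).
\end{equation}
Replacing $\kappa$ by the curvature $\kappa_0$ of a smooth metric on $K_{\cX/B}$ over all of $\cX$, we get a closed current $\theta_0$ on $B$. Its class is the (relative) \emph{CM class}.

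\begin{theorem}\label{thm-min}
Either $m\equiv-\infty$, or $m$ is $\theta$-plurisubharmonic on $B^\circ$. In the second case $\theta+dd^cm$ extends to a closed positive current on $B$ in the CM class.
\end{theorem}

So if the Mabuchi functional is bounded below on one smooth fibre, it is bounded below on all smooth fibres outside a locally pluripolar set. The theorem is an infinite dimensional form of Kiselman's minimum principle \cite{Ki78}. It was known where the fibres carry cscK metrics. There $\theta+dd^cm$ is the Weil--Petersson form of Fujiki--Schumacher \cite{FS}; see also \cite{DN}, \cite{LWX}. Their formula supplies the strict form of the theorem.

\begin{corollary}\label{cor-cm}
Suppose that $B$ is compact K\"ahler and $T$ is trivial. If the Mabuchi functional of one smooth fibre is bounded below, then the CM class is pseudoeffective. It is big if one smooth fibre is cscK, has no non-trivial holomorphic vector field with zeros, and has injective Kodaira--Spencer map.
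\end{corollary}

For projective families, results of this kind have been obtained from Chow or Hilbert stability \cite{FR} and, for Fano fibres, from K-stability \cite{CP}.

The second part concerns the existence of minimizers. When $T$ is a maximal torus, extremal metrics persist under small $T$-equivariant deformations \cite{FS}, \cite{LS}, \cite{RST}. The analogy with geometric invariant theory suggests much more.

\begin{question}\label{q}
Is the existence of a cscK or extremal metric, with a given maximal torus, an open condition for the analytic Zariski topology?
\end{question}

The question goes back to Donaldson \cite{Do}, who considered algebraic families with finite automorphism groups. For Fano manifolds Zariski openness is proved in \cite{Do}, \cite{Od}; see \cite{BLX} for K-semistability. Zhang--Zhou \cite{ZZ} proved it for projective surfaces under a bound on the Sobolev constant. Dervan \cite{De} deduced from the solution of the Yau--Tian--Donaldson conjecture that, for polarised manifolds with finite automorphism groups, the cscK locus is a countable intersection of Zariski open sets.

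These arguments rest on an ample line bundle. A K\"ahler family may have no line bundles and no Hilbert scheme, so the analytic subset has to come from somewhere else. We obtain it from the singularities of a plurisubharmonic function. The function $m$ itself will not do, since it can be finite on fibres with no minimizer. The \textbf{key observation} is that the following two facts can be combined:
\begin{enumerate}
\item the minimum principle survives a small perturbation of $\cM_b$, depending on finitely many points of $X_b$, which detects every failure of coercivity;
\item a potential of energy and entropy at most $R$ can be moved to all fibres within distance $e^{-\Lambda R}$, and its Mabuchi energy changes only by a small fraction of $R$.
\end{enumerate}
They force a logarithmic singularity of definite size over each bad fibre. Let $\Aut_r(X)$ be the reduced automorphism group, the connected group whose Lie algebra consists of the holomorphic vector fields with zeros. Our main result answers Question \ref{q}.

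\begin{theorem}\label{thm-an}
There is a closed analytic subset $\Sigma\subset B$ such that, for $b\in B^\circ$, the following are equivalent:
\begin{itemize}
\item $b\notin\Sigma$;
\item $T$ is a maximal compact torus of $\Aut_r(X_b)$, and $[\omega_b]$ contains an extremal metric.
\end{itemize}
For trivial $T$, the second condition says that $\Aut_r(X_b)$ is trivial and $[\omega_b]$ contains a cscK metric.
\end{theorem}

Of course $\Sigma$ may be all of $B$. For a non-algebraic example, take a K3 surface $X$ without curves, a K\"ahler class $\alpha$ on it, and $0<\ep<\sqrt{\alpha^2}$. The one-point blow-ups of $X$, with the K\"ahler classes $\alpha-\ep[E]$, form a family over $X$. Hence either none of them is cscK, or all but finitely many points of $X$ give a cscK blow-up.

Since $\Sigma$ is analytic across the singular fibres, the theorem also applies over quasi-projective bases, where no torus need be specified.

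\begin{corollary}\label{cor-alg}
In any smooth algebraic family $(X_b,L_b)$ of polarised manifolds, the set of $b$ such that $c_1(L_b)$ contains an extremal metric is constructible.
\end{corollary}

\section{The Mabuchi functional in a family}

We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\iota_\xi\Omega=-d\mu^\xi$ for $\xi\in\ft={\rm Lie}\,T$. The index $b$ is often omitted. Write
$$\nu=\omega^n/V,\qquad \omega_\vp=\omega+dd^c\vp,\qquad \MA(\vp)=\omega_\vp^n/V,\qquad \mu^\xi_\vp=\mu^\xi+d^c\vp(\xi).$$
For $\vp\in\cH_b$ the image of $\mu_\vp$ is a polytope independent of $\vp$. We refer to \cite{GZ} for standard pluripotential theory.

Parallel transport along the $\Omega$-orthogonal complement of the fibres gives $T$-equivariant diffeomorphisms between smooth fibres. They preserve $\omega$ and $\mu$. So we can normalize $\int\mu\,\nu=0$ on all smooth fibres at once. The affine function $\ell$ is defined by requiring $\ell(\mu)$ to be the $L^2$ projection of the scalar curvature to the affine functions of $\mu$. It does not depend on the invariant compatible complex structure \cite[\S3]{Le}, and hence not on $b$.

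\subsection{Energies}
For closed real $(1,1)$-forms $\alpha_j$ and smooth functions $f_j$, the energy pairing on a fibre is
$$(\alpha_0,f_0)\cdots(\alpha_n,f_n):=\sum_{j=0}^n\int_{X_b} f_j\bigwedge_{i<j}\alpha_i\wedge\bigwedge_{i>j}(\alpha_i+dd^cf_i).$$
It is symmetric and multilinear in the pairs. For data defined on the total space, it is a function on the base, and a telescoping sum gives
\begin{equation}\label{pair}
dd^c\big[(\alpha_0,f_0)\cdots(\alpha_n,f_n)\big]=\pi_*\Big(\bigwedge_j(\alpha_j+dd^cf_j)-\bigwedge_j\alpha_j\Big).
\end{equation}
Put
$$E(\vp)=\frac{(\omega,\vp)^{n+1}}{(n+1)V},\qquad E^\alpha(\vp)=\frac{(\alpha,0)(\omega,\vp)^n}{V},\qquad H(\vp)=\Ent(\MA(\vp)),$$
where $\Ent(f\nu)=\int f\log f\,\nu$. Let $E_\ell$ be the primitive of $\vp\mapsto\ell(\mu_\vp)\MA(\vp)$ vanishing at $0$. The Chen--Tian formula is
$$\cM=H+G,\qquad G:=E^\kappa+E_\ell.$$
Both terms are unchanged when a constant is added to $\vp$. If $w$ is a smooth invariant function on the total space and $\Omega_w=\Omega+dd^cw$, then (Lemma \ref{lem-app1})
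\begin{equation}\label{Eell}
dd^cE_\ell(w_b)=\frac{\pi_*\big(\ell(\mu_w)\Omega_w^{n+1}-\ell(\mu)\Omega^{n+1}\big)}{(n+1)V}.
\end{equation}

We measure the size of a potential by
$$\cJ(\vp):=E(\vp)-\int\vp\,\MA(\vp)=E^\omega(\vp)-nE(\vp)\geq 0.$$
The functional $E$ is increasing and concave. More precisely, with $I(\vp,\psi)=\int(\vp-\psi)(\MA(\psi)-\MA(\vp))$, one has
\begin{equation}\label{dual}
E(\psi)-\int\psi\,\MA(\vp)\leq\cJ(\vp)-\frac{I(\vp,\psi)}{n+1}.
\end{equation}

\subsection{Coercivity}
The imaginary part of the complexified torus acts by automorphisms $g_\xi$, $\xi\in\ft$. Here $g_\xi$ is the time one flow of a fixed positive multiple of the gradient of $\mu^\xi$, normalized so that
$$g_\xi^*\Omega=\Omega+dd^c\tau_\xi,\qquad\tau_\xi:=\int_0^1\mu^\xi\circ g_{s\xi}\,ds.$$
The Kempf--Ness function $\xi\mapsto\tau_\xi(x)$ is convex, with gradient $\mu(g_\xi x)$. The action $\xi\cdot\vp:=\tau_\xi+\vp\circ g_\xi$ preserves $E$, $\cM$ and Darvas' distance $d_1$ \cite{Da}. Since $\tau_\xi\circ g_{-\xi}=-\tau_{-\xi}$, we have
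\begin{equation}\label{orbit}
\cJ(\xi\cdot\vp)=\cJ(\vp)+\int\tau_{-\xi}\,\MA(\vp).
\end{equation}
Put $\cJ_T(\vp)=\inf_\xi\cJ(\xi\cdot\vp)$ and
$$\sigma(b):=\sup\{\delta>0;\ \ \cM_b-\delta\cJ_T\text{ is bounded below on }\cH_b\},$$
with $\sup\emptyset=0$. We use the following known result.

\begin{theorem}\label{thm-known}
We have $\sigma(b)>0$ if and only if $T$ is a maximal compact torus of $\Aut_r(X_b)$ and $[\omega_b]$ contains an extremal metric.
\end{theorem}

For maximal $T$, existence follows from coercivity by Chen--Cheng \cite{CC} and He \cite{He} (see also \cite{HL}), and the converse is in \cite{AJL}. The introduction of \cite{BJT} states both in this form. Suppose on the other hand that $T$ lies in a larger torus $T'$. Take a $T'$-invariant reference metric and $\xi\in\ft'\setminus\ft$. Then $\cM(\tau_{s\xi})$ is affine in $s$, while $\cJ_T(\tau_{s\xi})\to\infty$ as $s\to\pm\infty$, by \eqref{proper} below for $T'$. So $\sigma(b)=0$.

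\subsection{Two kinds of constants}\label{const}
In this subsection and in Sections 4--6 we fix a coordinate ball $U\Subset B$, and $b$ ranges over $U^\circ=U\cap B^\circ$. To get across the singular fibres we need the following convention.
\begin{itemize}
\item Constants named $C,A,a,\Lambda$ are \emph{uniform}: they do not depend on $b\in U^\circ$.
\item Constants named $K$ are only locally bounded in $b\in U^\circ$. The phrase ``$R$ is large'' means $R\geq K$.
\end{itemize}
No constant depends on the potentials. The constants $K$ may depend on all parameters chosen so far, and $C_c$ is a uniform constant depending on a parameter $c$.

The standard comparisons between energies \cite[\S1]{BJT} give
\begin{equation}\label{comp}
\begin{aligned}
&\textstyle\int|\vp|\,\nu\leq K,\quad C^{-1}\cJ(\vp)\leq-E(\vp)\leq C\cJ(\vp)+K&&\text{if }\sup\vp=0,\\
&C^{-1}\cJ(\vp)\leq d_1(0,\vp)\leq C\cJ(\vp)+K&&\text{if }E(\vp)=0.
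\end{aligned}
\end{equation}
The path $\tau_{s\xi}$ is a geodesic, so $d_1(0,\tau_\xi)=\int|\mu^\xi|\,\nu$. This is a norm on $\ft$ independent of $b$. By the triangle inequality there is a uniform $a>0$ with
\begin{equation}\label{proper}
a|\xi|\leq\cJ(\vp)+\cJ(\xi\cdot\vp)+K.
\end{equation}
In particular $\cJ$ and $d_1(0,\cdot)$ attain their minima on each orbit. By Gronwall's lemma, on $\pi^{-1}(\overline U)$ we have
\begin{equation}\label{lip}
|dg_\xi|_\Omega\leq e^{A|\xi|},\qquad|d\tau_\xi|_\Omega\leq e^{A|\xi|}.
\end{equation}

\begin{lemma}\label{lem-G}
Let $\alpha=2^{-n}$. If $\vp,\psi\in\cH_b$ and $\cJ(\vp),\cJ(\psi)\leq R$, then
$$|G(\vp)-G(\psi)|\leq C\,I(\vp,\psi)^\alpha(R+K)^{1-\alpha}+K.$$
In particular $|G|\leq C\cJ+K$.
\end{lemma}

\begin{proof}
We use the following estimate from \cite[\S1.2]{BJT}, which refines \cite[Lemma 5.8]{BBGZ}. If $\vp,\psi,v\leq0$ are bounded $\omega$-psh functions with $E\geq-R$, then
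$$\Big|\int(\vp-\psi)(\MA(v)-\nu)\Big|\leq C_nI(\vp,\psi)^\alpha R^{1-\alpha}.$$
Normalize $\sup\vp=\sup\psi=0$ and let $\chi=\max(\vp,\psi)$. Then $|\vp-\psi|=(\chi-\vp)+(\chi-\psi)$ and $I(\vp,\psi)=I(\vp,\chi)+I(\chi,\psi)$. So by \eqref{comp}, $\int|\vp-\psi|\,\MA(v)$ satisfies the asserted bound for every convex combination $v$ of $\vp,\psi,0$.

On $X_b$ we have $\kappa=\kappa_0+dd^cf$ with $f$ smooth, and $E^\kappa(\vp)-E^{\kappa_0}(\vp)=\int f(\MA(\vp)-\nu)$ is bounded by $K$. Moreover $\pm\kappa_0\leq C\Omega$ and $|\ell(\mu_v)|\leq C$. Hence the differential of $E^{\kappa_0}+E_\ell$ at $v$ is a measure dominated by $C\,\MA(v/2)$. Now integrate along the segment from $\psi$ to $\vp$. The last assertion is the case $\psi=0$.
\end{proof}

\section{The minimum principle}

\subsection{Filling a disc}
Consider a holomorphic map from a neighbourhood of the closed unit disc $\overline\Delta$ to $B^\circ$. Pull back the family and all its data, keeping the same notation. With $\mathsf g=-\log|\zeta|^2$, Green's formula reads $\fint_{\partial\Delta}f-f(0)=\int_\Delta\mathsf g\,dd^cf$.

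\begin{prop}\label{prop-fill}
Let $\vp_\zeta\in\cH_\zeta$ depend smoothly on $\zeta\in\partial\Delta$, and let $N,\eta>0$. Then $\vp$ extends to a smooth family $w_\zeta\in\cH_\zeta$, $\zeta\in\overline\Delta$, such that $\Omega_w\geq0$ on the total space and
$$\cM(w_0)+N\int_\Delta\mathsf g\,\pi_*\Omega_w^{n+1}\leq\fint_{\partial\Delta}\cM(\vp_\zeta)+\int_\Delta\mathsf g\,\theta+\eta.$$
\end{prop}

We solve an almost homogeneous Monge--Amp\`ere equation in the class of $\Omega-t\kappa$, and return to the class of $\Omega$ through a fibrewise Aubin--Yau equation. Such fibrewise approximations appear in \cite{CLP} and \cite{Be}, and the function $P$ below is close to the approximate K-energy of Darvas--Zhang \cite{DZ}. Step 2 is the maximum principle of Schumacher \cite{Sch} and P\u aun \cite{Pa}.

\begin{proof}
Adding $dd^c|\zeta|^2$ to $\Omega$ does not change $\theta$, because $\int\ell(\mu)\,\omega^n=-n\int\kappa\wedge\omega^{n-1}$. The change can be undone at the end by adding $|\zeta|^2-1$ to $w$. So we may assume that $\Omega$ is K\"ahler on the pulled back family. In this proof constants may depend on the disc and on $\vp$, but not on the small parameter $t>0$.

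\emph{Step 1: the construction.} Solve the Dirichlet problem
$$\Theta:=\Omega-t\kappa+dd^c\Phi>0,\qquad\Theta^{n+1}=t^2\Omega^{n+1},$$
with $\Phi_\zeta=\vp_\zeta-t\log(\MA(\vp_\zeta)/\nu)$ for $\zeta\in\partial\Delta$. On a compact K\"ahler manifold with boundary, such a problem has a unique smooth solution as soon as it has a smooth subsolution \cite{Gu}, \cite[Theorem A]{Bou12}. To find one, extend $\vp$ near the boundary, multiply it by a cut-off function of $|\zeta|$, and add a large multiple of $|\zeta|^2-1$. This gives a strictly $\Omega$-psh extension. Subtracting $t$ times a smooth extension of $\log(\MA(\vp_\zeta)/\nu)$ gives a subsolution for small $t$. The solution $\Phi=\Phi^t$ is $T$-invariant. It is bounded independently of $t$, from below by the subsolution and from above because $\Delta_\Omega\Phi\geq-C$.

On each fibre, let $w_\zeta$ be the Aubin--Yau solution of
$$\MA(w_\zeta)=e^{F}\nu,\qquad F:=(w-\Phi)/t.$$
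It is smooth in $\zeta$ by the implicit function theorem. By uniqueness it is invariant, and it equals $\vp_\zeta$ over $\partial\Delta$.

\emph{Step 2: $\Omega_w$ is positive.} In local coordinates $(\zeta,z)$ write $\Omega_w=dd^cu$. By construction
\begin{equation}\label{KE}
\Omega_w=\Theta+t\,dd^c\log\det(u_{j\bar k}).
\end{equation}
The function $u_{\zeta\bar\zeta}-u^{\bar kj}u_{\zeta\bar k}u_{j\bar\zeta}$ is globally defined, and we must show that it is positive. Take a point where it attains its minimum on a fibre. After a linear change of coordinates preserving $\zeta$, we have $u_{j\bar k}=\delta_{jk}$ and $u_{\zeta\bar k}=0$ at this point. Its fibre Laplacian is nonnegative there, so $\sum_j u_{\zeta\bar\zeta j\bar j}\geq\sum_{j,k}|u_{\zeta j\bar k}|^2$. This says that $(\log\det(u_{j\bar k}))_{\zeta\bar\zeta}\geq0$. By \eqref{KE}, the minimum value $u_{\zeta\bar\zeta}$ is positive.

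\emph{Step 3: $\sup_{X_0}|w-\Phi|\to0$ as $t\to0$.} Fix a small $\delta>0$. For $t,t'$ small enough,
$$\Omega-t\kappa+(1-\delta)dd^c\Phi^{t'}\geq\tfrac\delta2\Omega,\qquad(\delta/2)^{n+1}>t^2.$$
The maximum principle gives $\Phi^t\geq(1-\delta)\Phi^{t'}-C\delta$, and by symmetry $|\Phi^t-\Phi^{t'}|\leq C\delta$. Fix $t'$ and put $v=(1-\delta)\Phi^{t'}|_{X_0}\in\cH_0$. The equation for $w_0$ at the extrema of $w_0-v$ yields
$$\sup|w_0-v|\leq\sup|\Phi^t_0-v|+t\sup|\log(\MA(v)/\nu)|.$$
Thus $\limsup_{t\to0}\sup_{X_0}|w-\Phi|\leq C\delta$, and $\delta$ is arbitrary.

\emph{Step 4: an almost subharmonic function.} Consider the pairs $\fa=(\omega,w)$, $\fb=(\omega-t\kappa,\Phi)$ and $\fd=(\kappa,F)$, so that $\fa-\fb=t\fd$. Put
$$P:=\frac{\fa^{n+1}-\fb^{n+1}}{(n+1)tV}+E_\ell(w).$$
By \eqref{pair} and \eqref{Eell},
$$dd^cP+\theta=\frac{\pi_*\big((t^{-1}+\ell(\mu_w))\,\Omega_w^{n+1}\big)}{(n+1)V}+O(t).$$
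Since $\ell(\mu_w)$ is bounded and $\Omega_w>0$, Green's formula gives for small $t$
\begin{equation}\label{green}
P(0)+N\int_\Delta\mathsf g\,\pi_*\Omega_w^{n+1}\leq\fint_{\partial\Delta}P+\int_\Delta\mathsf g\,\theta+O(t).
\end{equation}

\emph{Step 5: comparison with $\cM$.} We have $\cM(w)=V^{-1}\fd\,\fa^n+E_\ell(w)$. Therefore
$$\cM(w)-P=\frac{1}{(n+1)V}\sum_{j=0}^n\fd\,(\fa^n-\fa^j\fb^{n-j})=\frac{t}{(n+1)V}\sum_{i=0}^{n-1}(i+1)\,\fd^2\fa^i\fb^{n-1-i}.$$
Over $\partial\Delta$ the functions $w$ and $F$ do not depend on $t$, so this is $O(t)$. On $X_0$, let $S_i=\omega_w^i\wedge\Theta^{n-1-i}$. It is a closed positive form of bounded mass. Expanding $\fd=(\kappa,0)+(0,F)$, we find
$$t\,\fd^2\fa^i\fb^{n-1-i}=t\,(\kappa,0)^2\fa^i\fb^{n-1-i}+2\int(w-\Phi)\,\kappa\wedge S_i-t\int dF\wedge d^cF\wedge S_i.$$
The first term is $O(t)$, because $w_0$ and $\Phi_0$ are bounded potentials of positive forms. The second tends to $0$ by Step 3, and the third is nonpositive. So $\cM(w_0)\leq P(0)+o(1)$, and \eqref{green} completes the proof.
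\end{proof}

\subsection{Proof of Theorem \ref{thm-min}}\label{sec-min}
An element of $\cH_b$ extends by parallel transport to a smooth family of potentials on the nearby fibres. Hence $m$ is upper semicontinuous.

Take a disc as above, a continuous function $f>m$ on $\partial\Delta$, and $\eta>0$. We can divide the circle into finitely many arcs, so that near each closed arc there is a smooth family of potentials with $\cM<f$. Join consecutive families by convex combinations over short intervals. On these combinations $\cM$ is bounded, independently of the lengths of the intervals. So we obtain a smooth loop $\vp_\zeta$ with $\fint\cM(\vp_\zeta)\leq\fint f+\eta$. Apply Proposition \ref{prop-fill}, and let $\eta\to0$ and $f\searrow m$. This gives
$$m(0)\leq\fint_{\partial\Delta}m+\int_\Delta\mathsf g\,\theta.$$
As $B^\circ$ is connected, the first assertion follows.

Now we cross the singular fibres. Choose smooth volume forms on $\cX$ and $B$. Let $\nu^0$ be their quotient, and take $\kappa_0=dd^c\log\nu^0$. The ratio $\nu/\nu^0=\Omega^n\wedge\pi^*dV_B/(V\,dV_\cX)$ is smooth on all of $\cX$. Hence
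$$h(b):=\int_{X_b}\log(\nu/\nu^0)\,\nu$$
is smooth on $B^\circ$ and bounded above near each point of $B$, and $\theta=\theta_0+dd^ch$ on $B^\circ$. Locally on $B$ we have $\theta_0\leq C\pi_*\Omega^{n+1}=dd^cq$, where $q$ is psh, and smooth on $B^\circ$. So $m+h+q$ is psh on $B^\circ$ and locally bounded above. It extends to a psh function $v$ across $B\setminus B^\circ$.

In particular $m+h\in L^1_{loc}(B)$, and locally
$$\theta_0+dd^c(m+h)=\theta_0-dd^cq+dd^cv.$$
The currents $\theta_0$ and $dd^cq$ are direct images of smooth forms, so they have no mass on $B\setminus B^\circ$. The displayed current is therefore positive on $B$. \qed

\begin{proof}[Proof of Corollary \ref{cor-cm}]
The first assertion is contained in Theorem \ref{thm-min}. In the second case the nearby fibres have cscK potentials $w_b$ depending smoothly on $b$ \cite{FS}, and $m(b)=\cM_b(w_b)$ by \cite{BB}. By \eqref{pair}, $\theta+dd^cm$ is there the fibre integral \eqref{theta} formed with $\Omega_w$. This is the Weil--Petersson form, which is positive definite where the Kodaira--Spencer map is injective \cite{FS}. A class is big if it contains a positive current whose absolutely continuous part has positive volume \cite{Bou02}.
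\end{proof}

\section{Attenuated potentials}

The value of a potential at a point is not controlled by its energy. We replace it by Kiselman's attenuation \cite{Ki79}, whose use in regularization is due to Demailly \cite{Dem}. The conventions of \S\ref{const} are in force.

\subsection{Definition and plurisubharmonicity}
Cover $\pi^{-1}(\overline U)$ by finitely many open sets $W_i\Subset\cX$. We may assume that near $\overline W_i$ we have $\Omega=dd^c\rho_i$, and that the coherent sheaf $\ker d\pi$ is generated there by holomorphic vector fields $v_{i1},\dots,v_{iN}$. For a vector $e$ tangent to a smooth fibre, put
$$|e|_i=\min\Big\{|\mathbf a|;\ \ \mathbf a\in\bC^N,\ e=\sum_j\mathbf a_jv_{ij}\Big\}.$$
Two systems of generators are locally related by holomorphic matrices. So these Hermitian norms are uniformly equivalent on overlaps, and also $|e|_\Omega\leq C|e|_i$. Glue them by a partition of unity. Let $d$ be the resulting distance on $X_b$, with balls $B(x,r)$. It is equivalent to the $\omega_b$-distance up to a factor $K$.

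Let $c>0$ be smaller than a suitable uniform constant. For a continuous $\omega$-psh function $\vp$ on $X_b$, define
$$\vp^c(x):=\inf_{0<r<c}\Big(\sup_{B(x,r)}\vp-c\log r\Big).$$
Then $\vp\leq\vp^c\leq\sup\vp+1$.

There is a local version with exact positivity. Let $x\in W_i$, let $z\in\bC$ be small, and let $\mathbf a$ be a measurable map from $[0,1]$ to the closed unit ball of $\bC^N$. Denote by $\Gamma_{\mathbf a}(x,z)$ the value at time one of the solution of
$$\dot\gamma(s)=z\sum_j\mathbf a_j(s)v_{ij}(\gamma(s)),\qquad\gamma(0)=x.$$
It is holomorphic in $(x,z)$ and lies in the fibre of $x$. Put
$$Q_i\vp(x):=\inf_{0<r<c}\Big(\sup_{\mathbf a}\,(\rho_i+\vp)(\Gamma_{\mathbf a}(x,r))-c\log r\Big).$$

\begin{lemma}\label{lem-Q}
The function $Q_i\vp$ is psh on $X_b\cap W_i$, and $|Q_i\vp-\rho_i-\vp^c|\leq Cc$. If $w$ is a continuous $\Omega$-psh function on the family over a disc, and $x(\zeta)\in W_i$ is a holomorphic section, then $Q_iw_\zeta(x(\zeta))$ is subharmonic.
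\end{lemma}

\begin{proof}
The set of all points $\Gamma_{\mathbf a}(x,z)$ depends only on $x$ and $r=|z|$. By the definition of $d$, it lies between $B(x,r/C)$ and $B(x,Cr)$, and $\rho_i$ varies on it by at most $Cr$. This gives the estimate.

The supremum over $\mathbf a$ is that of an equicontinuous family of psh functions of $(x,z)$, or of $(\zeta,z)$ in the second case. So it is psh, and it does not depend on $\arg z$. The same is true after subtracting $c\log|z|$. By Kiselman's minimum principle \cite{Ki78}, the infimum over $0<|z|<c$ is psh.
\end{proof}

\subsection{Estimates}
In the Appendix (Lemma \ref{lem-app2}) we prove that, for every $\gamma>0$,
\begin{equation}\label{ball}
\sup_{B(x,r)}\vp\geq\gamma\log r+C_\gamma E(\vp)-K\qquad\text{if }\sup\vp=0,\ 0<r<1.
\end{equation}
We take $C_\gamma\geq1$. For the rest of this section, $\vp$ is a continuous $\omega$-psh function and $\lambda$ is a probability measure on $X_b$, with
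\begin{equation}\label{hyp}
\sup\vp=0,\qquad-E(\vp)\leq R,\qquad\Ent(\lambda)\leq R.
\end{equation}

\begin{lemma}\label{lem-att}
\begin{enumerate}
\item For large $R$ we have $\vp^c\geq-C_cR$, and $|\vp^c(x)-\vp^c(x')|\leq c$ whenever $d(x,x')\leq e^{-C_cR}$.
\item For $\eta>0$ there is a uniform $c(\eta)>0$ such that, for $c\leq c(\eta)$ and large $R$,
$$\int(\vp^c-\vp)\,d\lambda\leq\eta R.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $\gamma=c/2$ in \eqref{ball}. This gives the lower bound. Since $\vp^c\leq1$, it also shows that only radii $r\geq2e^{-C_cR}$ matter in the infimum. For these radii $B(x',r/2)\subset B(x,r)$, so $\vp^c(x')\leq\vp^c(x)+c\log2$.

(2) Fix $\gamma$ and put $r=\exp(-C_\gamma R/\gamma)$. By \eqref{ball}, $\sup_{B(x,r)}\vp\geq3\gamma\log r$ for large $R$. Cover $X_b$ by at most $Kr^{-2n}$ balls $B(x_j,r)$. Take a unit coordinate ball of $X_b$ centred at $x_j$, and a potential $\rho$ of $\omega$ on it with $\|\rho\|_{C^1}\leq K$. Choose $s=Kr$ so that $B(x_j,2r)\subset\{|z|\leq s\}$. The function $f(s)=\max_{|z|\leq s}(\rho+\vp)$ is convex in $\log s$. Hence, for large $R$,
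$$f(2s)-f(s)\leq\log2\cdot\frac{f(1)-f(s)}{\log(1/s)}\leq3\gamma.$$
By the uniform Skoda estimate there are $a_n,C_n>0$ such that $\int_{|z|\leq1}e^{-a_nv}\leq C_n$ for all psh $v\leq0$ on $\{|z|<2\}$ with $\max_{|z|\leq1}v\geq-1$. Apply it to $v(z)=((\rho+\vp)(sz)-f(2s))/3\gamma$ and sum over $j$. We get
$$\int_{X_b}\exp\Big(\frac{a_n}{3\gamma}\big(\sup_{B(x,r)}\vp-\vp(x)\big)\Big)\,\nu(x)\leq K.$$
Now use the entropy inequality $\int v\,d\lambda\leq\Ent(\lambda)+\log\int e^v\nu$ and the definition of $\vp^c$:
$$\int(\vp^c-\vp)\,d\lambda\leq\frac{3\gamma}{a_n}(R+\log K)+\frac{c\,C_\gamma}{\gamma}R.$$
It remains to choose first $\gamma$ and then $c$ small.
\end{proof}

Using both parts with $\eta=1$ and $c=c(1)$, we obtain in particular
\begin{equation}\label{L1}
\int|\vp|\,d\lambda\leq CR.
\end{equation}

\subsection{Smoothing}

\begin{lemma}\label{lem-smooth}
For $\eta>0$ there is a uniform $\Lambda$ with the following property. If $R$ is large and $\vp,\lambda$ are $T$-invariant and satisfy \eqref{hyp}, then there is $\psi\in\cH_b$ with
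$$\omega_\psi\geq\Lambda^{-1}\omega,\quad\|\psi\|_{C^2}\leq e^{\Lambda R},\quad\vp-1\leq\psi\leq2,\quad\int(\psi-\vp)\,d\lambda\leq\eta R.$$
\end{lemma}

\begin{proof}
We glue local approximations as in \cite{BK}. Choose open sets $W_i''\Subset W_i'\Subset W_i$, with the $W_i''$ still covering $\pi^{-1}(\overline U)$. Let $\vartheta$ be a smooth probability density with compact support in the unit ball of $\bC^N$, whose points we regard as constant maps $\mathbf a$. Let $\delta=e^{-2C_cR}$, with $C_c$ from Lemma \ref{lem-att}. On $X_b\cap W_i'$ put
$$\psi_i(x):=\int Q_i\vp(\Gamma_{\mathbf a}(x,\delta))\,\vartheta(\mathbf a)\,d\mathbf a-\rho_i(x).$$
By Lemmas \ref{lem-Q} and \ref{lem-att}(1), $\psi_i$ is $\omega$-psh and $|\psi_i-\vp^c|\leq Cc$. The point $\Gamma_{\mathbf a}(x,\delta)$ is a holomorphic function of $(x,\delta\mathbf a)$, and in the second variable it is a submersion to $X_b$. So derivatives in $x$ can be traded for derivatives in $\delta\mathbf a$. Integrating by parts, we see that $\psi_i$ is smooth, with $\|\psi_i\|_{C^2}\leq KR\delta^{-2}$.

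Choose smooth $\chi_i:\cX\to[-1,0]$, equal to $0$ on $W_i''$ and to $-1$ outside a compact subset of $W_i'$. Let $\tilde\psi$ be the regularized maximum, of width $c$, of the functions $\psi_i+C'c\chi_i$. For a large uniform $C'$, the $i$-th function does not contribute near $\partial W_i'$. Thus $\tilde\psi$ is smooth on $X_b$, and after enlarging the constants,
$$\omega_{\tilde\psi}\geq-Cc\,\omega,\qquad|\tilde\psi-\vp^c|\leq Cc,\qquad\|\tilde\psi\|_{C^2}\leq e^{C_cR}.$$
Let $\psi$ be the $T$-average of $\tilde\psi/(1+2Cc)$. For small $c$ it has the first three properties. Since $\vp$ and $\lambda$ are invariant,
$$\int(\psi-\vp)\,d\lambda\leq\int(\vp^c-\vp)\,d\lambda+Cc+2Cc\int|\vp|\,d\lambda.$$
By Lemma \ref{lem-att}(2) and \eqref{L1}, this is at most $\eta R$ for a small uniform $c$.
\end{proof}

\section{Propagation of instability}

\subsection{Moving a potential}
The Mabuchi functional behaves badly under smoothing of the potential. We therefore move the Monge--Amp\`ere measure, which keeps the entropy fixed, and we use smoothing only to compare the energy parts.

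\begin{prop}\label{prop-move}
For $\eta>0$ there is a uniform $\Lambda$ with the following property. Suppose that $R$ is large, $|b'-b|\leq e^{-\Lambda R}$, and $\vp\in\cH_b$ satisfies $\cJ(\vp)\leq R$ and $H(\vp)\leq R$. Then there is $\vp'\in\cH_{b'}$ with
$$|\cM_{b'}(\vp')-\cM_b(\vp)|\leq\eta R,\qquad|\cJ_T(\vp')-\cJ_T(\vp)|\leq\eta R.$$
\end{prop}

\begin{proof}
Identify the two fibres by parallel transport along the segment $[b,b']$. Then $\omega,\nu,\mu$ and the $T$-action are the same on both. The two complex structures differ by at most $K|b-b'|$ in $C^2$. Primes will denote objects defined by the second one.

Let $\lambda=\MA(\vp)$. By Yau's theorem there is $\vp'\in\cH_{b'}$ with $\MA'(\vp')=\lambda$, and so $H'(\vp')=H(\vp)$. Normalize $\sup\vp=\sup\vp'=0$ and put
$$D(\psi)=E(\psi)-\int\psi\,d\lambda,\qquad D'(\psi)=E'(\psi)-\int\psi\,d\lambda.$$
By \eqref{dual}, the maxima of these concave functionals are $\cJ(\vp)$ and $\cJ'(\vp')$.

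We have no bound for $\cJ'(\vp')$ yet, so put $s=\min\{1,2R/\cJ'(\vp')\}$. Concavity and \eqref{comp} give $-E'(s\vp')\leq CR$ and $D'(s\vp')\geq s\cJ'(\vp')$. Fix a small $\eta'>0$. Apply Lemma \ref{lem-smooth}, with $CR$ in place of $R$, to $\vp$ on $X_b$ and to $s\vp'$ on $X_{b'}$. We obtain $\psi$ and $\psi'$ with
$$D(\psi)\geq\cJ(\vp)-\eta'R,\qquad D'(\psi')\geq s\cJ'(\vp')-\eta'R.$$
Their $C^2$ norms are at most $e^{\Lambda_0R}$, and their K\"ahler forms are at least $\Lambda_0^{-1}\omega$, for a uniform $\Lambda_0$.

The functionals $E$ and $G$ are integrals of polynomials of degree at most $n+2$ in the $2$-jet of the potential. So if $\Lambda\geq(n+3)\Lambda_0$ and $R$ is large, then $\psi$ and $\psi'$ are K\"ahler potentials for both complex structures, and $|E-E'|\leq1$ and $|G-G'|\leq1$ at each of them. It follows that
$$s\cJ'(\vp')\leq D(\psi')+2\eta'R\leq\cJ(\vp)+2\eta'R<2R.$$
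Hence $s=1$. In the other direction,
$$\cJ'(\vp')\geq D'(\psi)\geq\cJ(\vp)-2\eta'R\geq\cJ'(\vp')-4\eta'R.$$
Thus $|\cJ(\vp)-\cJ'(\vp')|\leq2\eta'R$, and $\psi$ almost maximizes both $D$ and $D'$. By \eqref{dual}, $I(\vp,\psi)$ and $I'(\vp',\psi)$ are at most $4(n+1)\eta'R$. Also $\cJ(\psi),\cJ'(\psi)\leq CR$, by \eqref{comp} and $\vp-1\leq\psi\leq2$. Lemma \ref{lem-G} on the two fibres now gives
$$|\cM_b(\vp)-\cM_{b'}(\vp')|=|G(\vp)-G'(\vp')|\leq C(\eta')^\alpha R+K.$$

Finally, by \eqref{proper} the minima defining $\cJ_T(\vp)$ and $\cJ_T(\vp')$ are attained with $|\xi|\leq CR$. For such $\xi$, \eqref{lip} gives $|\tau_\xi-\tau'_\xi|\leq Ke^{(AC-\Lambda)R}\leq1$, after increasing $\Lambda$. By \eqref{orbit} the two minima differ by at most $2\eta'R+1$. The result follows by taking $\eta'$ small.
\end{proof}

\subsection{Almost flat directions}
Convexity along geodesics turns a failure of coercivity into a statement at every scale, as in the openness arguments of \cite{PTT} and \cite{BJT}.

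\begin{prop}\label{prop-flat}
There is a uniform $C_1\geq1$, and for each $\delta\in(0,1]$ a uniform $\Lambda$, with the following property. If $\sigma(b)<\delta$, $R$ is large and $|b'-b|\leq e^{-\Lambda R}$, then there is $\vp\in\cH_{b'}$ with
$$R\leq\cJ_T(\vp)=\cJ(\vp)\leq C_1R,\qquad\cM_{b'}(\vp)\leq C_1\delta R.$$
Consequently, $\sigma\leq C_1\delta$ on the closure of $\{\sigma<\delta\}$ in $U^\circ$.
\end{prop}

\begin{proof}
We have $\cM_b\geq-C\cJ_T-K$, by Lemma \ref{lem-G} and invariance. Since $\cM_b-\delta\cJ_T$ is unbounded below, there are $v\in\cH_b$ with $\cM_b(v)\leq\delta\cJ_T(v)$ and $\cJ_T(v)$ arbitrarily large. Normalize $E(v)=0$, and move $v$ in its orbit so that $L=d_1(0,v)$ is minimal. Then $\cM_b(v)\leq C\delta L$.

Let $(v_s)_{0\leq s\leq L}$ be the weak geodesic from $0$ to $v$, with unit speed for $d_1$. It is invariant and has bounded Laplacian \cite{C}, and $E$ vanishes on it. The functional $\cM_b$ is convex along it \cite{BB}, \cite{La}. So $\cM_b(v_s)\leq C\delta s$. Moreover, for every $\xi$,
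$$d_1(0,\xi\cdot v_s)\geq d_1(0,\xi\cdot v)-d_1(v,v_s)\geq s.$$
By \eqref{comp}, a suitable uniform multiple $s$ of $R$ gives $3R\leq\cJ_T(v_s)\leq\cJ(v_s)\leq CR$.

Approximate the bounded density of $\MA(v_s)$ in $L^1$ by uniformly bounded, smooth, positive, invariant probability densities. By Yau's theorem and Ko\l odziej's stability theorem, $v_s$ is a uniform limit of elements of $\cH_b$ with convergent entropy. The functionals $G,\cJ,\cJ_T$ are Lipschitz for the sup norm. So some element of $\cH_b$ satisfies $2R\leq\cJ_T\leq\cJ\leq CR$ and $\cM_b\leq C\delta R$. Its entropy is at most $CR$ by Lemma \ref{lem-G}. Move it to $X_{b'}$ by Proposition \ref{prop-move}, with error at most $\delta R$, and then minimize $\cJ$ over the orbit. This gives $\vp$.

If $b'\in U^\circ$ is a limit of points with $\sigma<\delta$, then such a $\vp\in\cH_{b'}$ exists for every large $R$. Hence $\sigma(b')\leq C_1\delta$.
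\end{proof}

\section{Analyticity of the non-extremal locus}

\subsection{The perturbed functional}
For $y=(y_1,\dots,y_k)\in X_b^k$ and $\vp\in\cH_b$, define
$$P_y(\vp):=\frac12\cJ(\vp)+\frac1k\sum_{j=1}^k\vp^c(y_j)-E(\vp).$$
It is unchanged when a constant is added to $\vp$. With $a$ as in \eqref{proper}, we call $y$ \emph{almost balanced} if $|\frac1k\sum_j\mu(y_j)|\leq a/8$.

\begin{lemma}\label{lem-detect}
We can choose $c\leq a/8A$ and $k$, uniformly and independently of $\delta$, so that the following holds for large $R$. For every $\vp$ as in Proposition \ref{prop-flat} there is an almost balanced $y\in X_{b'}^k$ such that
$$P_{y'}(\vp)\leq-R/5\qquad\text{whenever }\max_jd(y_j,y'_j)\leq e^{-CR}.$$
\end{lemma}

\begin{proof}
Normalize $\sup\vp=0$ and put $\lambda=\MA(\vp)$. By \eqref{comp} and Lemma \ref{lem-G}, $-E(\vp)$ and $\Ent(\lambda)$ are at most $C_2R$, with $C_2$ independent of $\delta$. By Lemma \ref{lem-att} we can fix $c$ so that
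$$\int(\vp^c-\vp)\,d\lambda\leq R/8,\qquad|\vp^c|\leq C_3R.$$
Since $\vp$ minimizes $\cJ$ in its orbit, differentiating \eqref{orbit} gives $\int\mu\,d\lambda=0$.

Choose $y_1,\dots,y_k$ independently with law $\lambda$, where $k>64(a^{-2}\sup|\mu|^2+C_3^2)$. By Chebyshev's inequality, with positive probability $y$ is almost balanced and $\frac1k\sum\vp^c(y_j)\leq\int\vp^c\,d\lambda+R/8$. For such $y$,
$$P_y(\vp)\leq\tfrac12\cJ(\vp)+\int\vp\,d\lambda-E(\vp)+\tfrac R4=-\tfrac12\cJ(\vp)+\tfrac R4\leq-\tfrac R4.$$
Lemma \ref{lem-att}(1) gives the estimate for nearby $y'$.
\end{proof}

We fix these $c$ and $k$. Let $Y^\circ$ be the $k$-fold fibre product of the family over $U^\circ$. Let $Y$ be a resolution of its closure in $\pi^{-1}(U)^k$ which is an isomorphism over $Y^\circ$. The projection $\varpi:Y\to U$ is proper, and $Y^\circ=\varpi^{-1}(U^\circ)$. For $\ep\in(0,1]$ and $y\in Y^\circ$ over $b$, put
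$$u_\ep(y):=\inf_{\cH_b}\,(\cM_b+\ep P_y).$$

\begin{lemma}\label{lem-psh}
Near each point of $Y$ there is a function $\tilde u$, psh or identically $-\infty$, such that $u_\ep-K\leq\tilde u\leq u_\ep+K$ on $Y^\circ$.
\end{lemma}

\begin{proof}
On a small connected neighbourhood, each $y_j$ stays in one set $W_{i_j}$. Replace $\vp^c(y_j)$ by $Q_{i_j}\vp(y_j)$ in the definition of $P_y$. Call the new functional $\hat P_y$ and the new infimum $\hat u$. By Lemma \ref{lem-Q}, this changes $u_\ep$ by a bounded amount. Testing with $\vp=0$ shows that $\hat u$ is bounded above. Moreover $\hat P$ is continuous along smooth families of potentials and points, since for bounded potentials very small radii do not affect $Q_i$. So $\hat u$ is upper semicontinuous on $Y^\circ$.

Take a holomorphic disc $y(\zeta)$ in this part of $Y^\circ$, and a smooth family $w$ over it with $\Omega_w\geq0$. Recall that $\cJ=E^\omega-nE$, and note that $\Omega\wedge\Omega_w^n\geq0$. Then \eqref{pair} and Lemma \ref{lem-Q} give
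$$dd^c\hat P_{y(\zeta)}(w_\zeta)\geq-N\pi_*\big(\Omega_w^{n+1}+\Omega^{n+1}\big),$$
with $N$ depending only on $n$ and $V$. Proposition \ref{prop-fill} absorbs the first term. Its filling $w$ of any loop $\vp_\zeta$ therefore satisfies
$$(\cM+\ep\hat P_{y(0)})(w_0)\leq\fint_{\partial\Delta}(\cM+\ep\hat P_{y(\zeta)})(\vp_\zeta)+\int_\Delta\mathsf g\,(\theta+N\pi_*\Omega^{n+1})+\eta.$$
Choose the loop as in \S\ref{sec-min}. We find that $\hat u$ is $\varpi^*(\theta+N\pi_*\Omega^{n+1})$-psh or identically $-\infty$. Take $h$ and $q$ as in \S\ref{sec-min}, with a larger constant in the definition of $q$. Then $\tilde u=\hat u+(h+q)\circ\varpi$ is psh or identically $-\infty$ on $Y^\circ$, and locally bounded above on $Y$. So it extends across $Y\setminus Y^\circ$.
\end{proof}

\subsection{Good configurations}
The function $u_\ep$ can be $-\infty$ for a reason unrelated to $\cM$: the functional $P_y$ may be unbounded below along the torus orbits. We have to rule this out. Put $\tau_\xi(y)=\frac1k\sum_j\tau_\xi(y_j)$, and call $y\in Y^\circ$ \emph{good} if $\tau_\xi(y)+\frac a4|\xi|$ is bounded below on $\ft$. For trivial $T$ every point is good.

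\begin{lemma}\label{lem-good}
There is a uniform $C_4$, independent of $\ep$, such that $\sigma(\varpi(y))\leq C_4\ep$ whenever $y$ is good and $u_\ep(y)=-\infty$.
\end{lemma}

\begin{proof}
Up to a constant, any $\vp\in\cH_b$ has the form $\xi\cdot\psi$, with $\cJ(\psi)=\cJ_T(\vp)$ and $\sup\psi=0$. Let $0<r<c$. By \eqref{lip}, $\tau_\xi$ varies by at most $K$ on $B(x,re^{-A|\xi|})$, and the image of this ball under $g_\xi$ contains $B(g_\xi x,re^{-2A|\xi|}/K)$. Therefore
$$\vp^c(x)\geq\tau_\xi(x)+\psi^c(g_\xi x)-2Ac|\xi|-K.$$
By \eqref{ball} with $\gamma=c$, we have $\psi^c\geq-C\cJ(\psi)-K$. Also $E(\vp)=E(\psi)\leq0$, and $\cJ(\vp)\geq a|\xi|-\cJ(\psi)-K$. Since $2Ac\leq a/4$, these inequalities add up to
$$P_y(\vp)\geq\tau_\xi(y)+\tfrac a4|\xi|-C_4\cJ_T(\vp)-K.$$
So if $y$ is good and $\sigma(b)>C_4\ep$, then $\cM_b+\ep P_y$ is bounded below.
\end{proof}

\begin{lemma}\label{lem-dense}
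If an irreducible analytic subset $Z\subset Y^\circ$ contains an almost balanced point $y^0$, then the good points are dense in $Z$.
\end{lemma}

\begin{proof}
Fix $\xi$. As $s\to\infty$, the continuous functions $\tau_{s\xi}(y)/s$ increase to
$$l_\xi(y)=\frac1k\sum_j\lim_{s\to\infty}\mu^\xi(g_{s\xi}y_j).$$
Each limit on the right is a critical value of $\mu^\xi$ on a smooth fibre. These values form a finite set independent of $b$. So $l_\xi$ is lower semicontinuous and takes finitely many values.

We have $dd^c(\tau_{s\xi}/s)\geq-\Omega/s$ on $\cX$. Hence on the connected manifold $Z_{reg}$, the upper semicontinuous regularization of $l_\xi$ is psh and agrees with $l_\xi$ almost everywhere. It attains its maximum, so it is constant. By lower semicontinuity this constant is at least $l_\xi(y^0)$, and $l_\xi(y^0)\geq-\frac a8|\xi|$ because $y^0$ is almost balanced.

Let $\xi$ run through a countable dense set, and note that $l_\xi(y)$ is Lipschitz in $\xi$. For almost every $y\in Z_{reg}$ we get $l_\xi(y)\geq-\frac a8|\xi|$ for all $\xi$. The convex function $\tau_\xi(y)+\frac a4|\xi|$ then has positive asymptotic slope in every direction, so it is bounded below.
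\end{proof}

\subsection{Proof of Theorem \ref{thm-an}}
Let $S=\{b\in B^\circ;\ \sigma(b)=0\}$. We show that $S\cap U$ is the intersection of $U^\circ$ with an analytic subset of $U$. The closure $\Sigma$ of $S$ in $B$ is then analytic, and $\Sigma\cap B^\circ=S$. By Theorem \ref{thm-known} this proves the result; its last sentence follows from the Matsushima--Lichnerowicz theorem.

Fix $\ep\in(0,1]$ with $2C_4\ep\leq1$, and let $b\in S\cap U$. Apply Proposition \ref{prop-flat} with $\delta=\ep/10C_1$, and then Lemma \ref{lem-detect}. For large $R$ and every $b'$ with $|b'-b|\leq e^{-\Lambda R}$, we find
\begin{equation}\label{deep}
u_\ep\leq\frac{\ep R}{10}-\frac{\ep R}5=-\frac{\ep R}{10}
\end{equation}
on a product of balls of radius $e^{-CR}$ around an almost balanced point of $X_{b'}^k$.

Let $F_b$ be the compact set of almost balanced points over $b$, and take any neighbourhood of $F_b$. By Fubini's theorem, for all sufficiently large $R$, \eqref{deep} holds on a subset of this neighbourhood of volume at least $K^{-1}e^{-\Lambda'R}$. The constant $\Lambda'$ depends on $\ep$, but \emph{not on $b$}. Put $p=20\Lambda'/\ep$. The integral of $e^{-pu_\ep}$ over the neighbourhood is at least $K^{-1}e^{\Lambda'R}$ for all large $R$, so it is infinite. By compactness, $F_b$ meets the set
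$$Z:=\{y\in Y^\circ;\ \ e^{-pu_\ep}\text{ is not integrable near }y\}.$$

By Lemma \ref{lem-psh}, $Z$ is locally on $Y$ the intersection of $Y^\circ$ with the zero set of the multiplier ideal of $p\tilde u$. This ideal is coherent by Nadel's theorem, so the closure $\overline Z$ is analytic in $Y$. Moreover $u_\ep=-\infty$ on $Z$, because by Skoda's theorem $e^{-p\tilde u}$ is integrable near each point where $\tilde u$ is finite. (See \cite[Chapter 5]{Dem2} for both theorems.)

Let $Z'$ be the union of those irreducible components of $\overline Z$ which contain an almost balanced point of $Y^\circ$. By Remmert's theorem, $A_\ep:=\varpi(Z')$ is analytic in $U$. We have just seen that it contains $S\cap U$.

By Lemmas \ref{lem-dense} and \ref{lem-good}, $\sigma\circ\varpi\leq C_4\ep$ on a dense subset of $Z'\cap Y^\circ$. The last assertion of Proposition \ref{prop-flat} then gives
$$S\cap U\ \subset\ A_\ep\cap U^\circ\ \subset\ \{\sigma\leq2C_1C_4\ep\}.$$
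Hence $S\cap U=U^\circ\cap\bigcap_\ep A_\ep$, and any intersection of analytic subsets is analytic. \qed

\begin{proof}[Proof of Corollary \ref{cor-alg}]
By Noetherian induction it suffices to show, for an irreducible base $B$, that the extremal locus or its complement contains a dense Zariski open set. For this we may replace $B$ by any variety dominating it.

Take a maximal torus in the automorphism group of the polarised geometric generic fibre. Its connected centralizer is the product of the torus and a unipotent group. Both the torus and this property spread out. So we may assume that $B$ is smooth and affine, and that a split torus $T_\bC$ acts on the fibres and is maximal in each $\Aut_r(X_b)$. We may also assume that the action lifts to a relatively very ample power of $L$, and that the weight subbundles of its direct image are trivial. Then the family embeds equivariantly in $\mathbb P^N\times B$.

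Take a smooth projective compactification $\overline B$. Take an equivariant projective resolution of the closure of the family in $\mathbb P^N\times\overline B$ which is an isomorphism over $B$. It carries an invariant K\"ahler form with a moment map, whose class on $X_b$ is a multiple of $c_1(L_b)$. By Theorem \ref{thm-an} and Chow's theorem, the non-extremal locus is Zariski closed in $B$.
\end{proof}

\section{Remarks}

The current of Theorem \ref{thm-min} sees the strictly unstable fibres through its Lelong numbers. Suppose that $m\not\equiv-\infty$, and that $\cM_b(\vp_j)\leq-\delta\cJ_T(\vp_j)$ for some $\delta>0$ and some sequence with $\cJ_T(\vp_j)\to\infty$. Move each $\vp_j$ to minimize $\cJ$ in its orbit, and apply Proposition \ref{prop-move} with $R_j=C\cJ_T(\vp_j)$. This gives $m\leq-\delta R_j/2C$ on the ball of radius $e^{-\Lambda R_j}$ around $b$. So $m$ has a positive Lelong number at $b$. By Siu's theorem, all such fibres lie over a countable union of proper analytic subsets.

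This does not describe the whole polar set of $m$, since the Mabuchi functional might tend to $-\infty$ sublinearly. We do not know whether $\{m=-\infty\}$ is always a countable union of analytic subsets. We also have no general description of the equality case in Theorem \ref{thm-min} when the infimum is not attained. It is natural to expect that the fibres over a disc on which $\theta+dd^cm$ vanishes have a common degeneration.

\section{Appendix}

The first lemma is familiar for product families \cite{BB}, \cite{La}.

\begin{lemma}\label{lem-app1}
Formula \eqref{Eell} holds on every smooth family.
\end{lemma}

\begin{proof}
Both sides vanish at $w=0$. We compare their derivatives in the direction of an invariant function $f$. Let $\xi$ be the linear part of $\ell$ and put $l=\ell(\mu_w)$. Then $(n+1)\,dl\wedge\Omega_w^n=-\iota_\xi\Omega_w^{n+1}$. As $\xi$ is tangent to the fibres, $\pi_*\iota_\xi=0$. Hence $d\pi_*(fl\,\Omega_w^n)=\pi_*(l\,df\wedge\Omega_w^n)$, and by type the same holds for $d^c$. Differentiate again and use $\pi_*\iota_\xi(d^cf\wedge\Omega_w^{n+1})=0$:
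$$dd^c\pi_*(fl\,\Omega_w^n)=\pi_*\Big(l\,dd^cf\wedge\Omega_w^n+\frac{d^cf(\xi)}{n+1}\,\Omega_w^{n+1}\Big).$$
After division by $V$, these are the two derivatives.
\end{proof}

\begin{lemma}\label{lem-app2}
Inequality \eqref{ball} holds, with $C_\gamma$ independent of $b\in U^\circ$.
\end{lemma}

\begin{proof}
Take coordinates $z$ on the total space $\cX$, centred at $x$ and obtained by translation from a finite atlas. Let $\chi$ be a fixed cut-off function, equal to $1$ for $|z|\leq1/4$ and supported in $|z|<1/2$. There is a uniform $t_0>0$ such that
$$v=t\chi\log(|z|^2+s^2)\leq0$$
is $\Omega$-psh for all $0<t\leq t_0$ and $0<s\leq1/4$. We restrict $v$ to $X_b$, and put $\beta=dd^c\log(|z|^2+s^2)$.

On $\{|z|\leq s\}$ we have $\beta\geq dd^c|z|^2/4s^2$. By Lelong's lower bound for the volume of an analytic set, $\MA(v)$ gives mass at least $C^{-1}t^n$ to $X_b\cap\{|z|\leq s\}$.

The mass of $\beta^n$ on $X_b\cap\{|z|\leq1/4\}$ is at most $Vt_0^{-n}$, as one sees by taking $t=t_0$. For $j<n$, the integral of $|\log(|z|^2+s^2)|$ against $\beta^j\wedge\omega^{n-j}$ over this set is at most $K$, because $\beta\leq C|z|^{-2}\Omega$. Outside this set $v$ is bounded. Hence
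$$-\int v\,\MA(v)\leq Ct^{n+1}\log(1/s)+K.$$
Since $E$ is concave, $E(v)\leq0$ and $\vp\leq0$, we get
$$E(\vp)\leq\int(\vp-v)\,\MA(v)\leq C^{-1}t^n\sup_{X_b\cap\{|z|\leq s\}}\vp+Ct^{n+1}\log(1/s)+K.$$
Choose $t\leq t_0$ with $C^2t\leq\gamma$, and choose $s=r/K$ so that $X_b\cap\{|z|\leq s\}\subset B(x,r)$. This gives \eqref{ball} with $C_\gamma=Ct^{-n}$.
\end{proof}

\end{document}
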